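\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\X}{\langle X\rangle}
\newcommand{\h}{\mathfrak h}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\sB}{\mathsf B}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Collapse of degree one Schr\"odinger maps in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth Schr\"odinger map from the plane to the sphere with degree one, finite mass, and energy close to that of the ground state collapses in finite or infinite time. No symmetry is assumed.
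\end{abstract}
\maketitle

\section{Introduction}

A Schr\"odinger map from the plane to the unit sphere is a solution $u:I\times\R^2\to\mathbb S^2\subset\R^3$ of
\begin{equation}\label{sm}
u_t=u\times\Delta u,\qquad u(0)=u_0 .
\end{equation}
The flow conserves the energy and the degree,
\[
E(u)=\frac12\int|\nabla u|^2,\qquad \deg u=\frac1{4\pi}\int\omega,\qquad \omega=u\cdot(\partial_1u\times\partial_2u).
\]
It also conserves the mass $\|u-\mathbf k\|_{L^2}^2$, where $\mathbf k=(0,0,1)$, when the mass is finite. The energy is invariant under the scaling $u(t,x)\mapsto u(\lambda^2t,\lambda x)$. In degree one $E\ge4\pi$, with equality exactly for the \emph{ground states}
\begin{equation}\label{gs}
Q(x)=\mathcal R\,Q_*\Big(\frac{x-x_0}{\lambda}\Big),\qquad Q_*(x)=\frac{(2x_1,-2x_2,|x|^2-1)}{1+|x|^2},
\end{equation}
where $\mathcal R\in SO(3)$, $x_0\in\R^2$ and $\lambda>0$. These are static solutions of infinite mass.

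Solutions of small energy are global, by \cite{BIKT} for the sphere and \cite{Li} for compact K\"ahler targets. Dodson and Marzuola \cite{DM} replaced smallness of the energy by smallness on each dyadic frequency block. One of their stated aims was to approach data of the size of the soliton without symmetry. Below $4\pi$, equivariant solutions scatter \cite{BIKT2}, while there are non-equivariant solitary waves of degree zero \cite{Wei,CH}.

Near a nonconstant harmonic map on the plane, the earlier results known to us assume equivariance. In that class, finite time blowup is equivalent to concentration of the harmonic map \cite{GKT1}, and the harmonic maps of degree at least three are asymptotically stable \cite{GKT2,GNT}. Degree two is treated in \cite{BPT}. The ground state is unstable in the energy norm and stable in a stronger norm \cite{BT}. Special families of solutions which blow up in finite time were constructed in \cite{MRR,P,JXYZ}, and infinite time bubble towers in \cite{Yin}. These constructions do not produce open sets of data.

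\begin{definition}
A map is \emph{smooth} if $\nabla u\in H^k$ for every $k$. A solution is smooth if $\nabla u\in C(I;H^k)$ for every $k$. For a map of degree one we put $\epsilon=(2E(u)-8\pi)^{1/2}$.
\end{definition}

By \cite{SSB,McG}, smooth data have a unique smooth solution on a maximal interval $(T_-,T_+)$, and $\|\nabla^3u(t)\|_{L^2}$ is unbounded near a finite endpoint. If $\epsilon$ is small, Lemma \ref{lmod} below gives a $C^1$ family of ground states $Q(t)$, with scale $\lambda(t)$ and center $x_0(t)$, such that
\[
\|\nabla(u(t)-Q(t))\|_{L^2}\lesssim\epsilon .
\]
In particular, almost all of the energy lies at distance $O(\lambda(t))$ from $x_0(t)$, and $\|\nabla u(t)\|_{L^\infty}\gtrsim\lambda(t)^{-1}$.

\begin{theorem}[Collapse]\label{t1}
There are absolute constants $\epsilon_*,C>0$ with the following property. Let $u_0$ be a smooth map of degree one with $\epsilon\le\epsilon_*$ and $u_0-\mathbf k\in L^2$. Then either $T_+<\infty$ and
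\[
\lambda(t)^2\le C\epsilon\,(T_+-t),
\]
or $T_+=\infty$ and
\[
\liminf_{t\to\infty}\ \lambda(t)\sqrt{\log t}\le C\|u_0-\mathbf k\|_{L^2}.
\]
\end{theorem}

\begin{remark}
The hypotheses define an open set of smooth finite mass maps in the $H^1$ topology. It is not empty, since cutting off $Q_*$ at a large radius $R$ gives $\epsilon\lesssim R^{-1}$. Thus blowup in finite or infinite time is stable, and in this range of energies it is unavoidable. By the symmetries of \eqref{sm}, the theorem also holds for negative times and in degree $-1$. An analogous theorem for the critical KdV equation is due to Merle \cite{Merle}.
\end{remark}

\begin{remark}
We do not decide which alternative occurs for given data, and in the second one we obtain collapse only along a sequence of times. The rate is probably not sharp: the equivariant harmonic map heat flow \cite{WZZ} suggests $1/\log t$. Nothing is claimed about the large data problem in degree zero.
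\end{remark}

\subsection{Outline of argument}
Theorem \ref{t1} follows from two estimates which do not require finite mass. In both, $u$ is a smooth solution of degree one with $0<\epsilon\le\epsilon_*$.

\begin{theorem}[Interaction Morawetz estimate]\label{t2}
On any compact time interval $I$,
\[
\int_I\|\nabla(u(t)-Q(t))\|_{L^8}^4\,dt\lesssim\epsilon^3\sup_{t\in I}\|\nabla^2u(t)\|_{L^2}.
\]
\end{theorem}

\begin{theorem}[Regularity]\label{t3}
There is an absolute constant $\beta>0$ such that, for $0\le T<T_+$,
\[
\sup_{[0,T]}\|\nabla^3u\|_{L^2}\le C(u_0)+T^{2-\beta}+\sup_{[0,T]}(\lambda+\lambda^{-1})^{2/\beta}.
\]
\end{theorem}

Theorem \ref{t3} shows that a singularity can form in finite time only through degeneration of the scale. Theorem \ref{t2} excludes periodic solutions and solitary waves in this class. If the scale stays in a compact set, the two theorems force $u(t)$ to approach the ground states along a sequence of times. This is impossible when the mass is finite.

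As in \cite{DM,DS,IT}, we obtain bilinear estimates from the interaction Morawetz identities of \cite{PV,CGT}. The local conservation laws go back to \cite{GS}; see \cite{TZ} for a related physical space method. Unlike \cite{DM}, we use no gauge and no frequency decomposition. There are three main points.

First, let $b=\partial_1u+u\times\partial_2u$, the field which measures the failure of $u$ to be holomorphic. The force on $b$ is, up to a gradient, a quadratic expression in the Hopf differential. It is controlled by exactly the norm which the interaction Morawetz identity provides. A similar structure holds for second derivatives of $u$.

Second, the force exerted by the soliton is not small. We apply the identity to $b(x)\otimes b(y)$ with the weight $\sqrt{1+|x|^2+|y|^2}$, which has the right bilaplacian in $\R^4$. The force of the soliton is then absorbed circle by circle, because angular momentum is quantized.

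Third, the remaining component of $\nabla u$ contains the soliton, which must be subtracted. For this component we use a convex weight which is flat when the first variable is near the soliton. Weights of this kind were introduced in $N$-body scattering \cite{Graf,Yaf}.

Section \ref{swarm} contains the linear identities, and Section \ref{shm} the elliptic estimates near a ground state. Section \ref{seq} computes the forces. Theorems \ref{t2}, \ref{t3} and \ref{t1} are proved in Sections \ref{smor}, \ref{sreg} and \ref{sfin}. Constants in $\lesssim$ and $O(\cdot)$ are absolute. We write $\|\cdot\|_p=\|\cdot\|_{L^p(\R^2)}$ and $[B]=\|B\|_{\dot H^{1/2}(\R^2)}$.

\section{A warmup result}\label{swarm}

Call $\mu$ a \emph{test function} if $|\mu|\le1$ and $|\nabla\mu(x)|\le|x-y|^{-1}$ for some point $y$. Multiplication by $\mu$ is bounded on $L^4$ and, by Hardy's inequality, on $\dot W^{1,4/3}$. By interpolation it is bounded on $\dot H^{1/2}$. With the Sobolev and Hardy inequalities this gives
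\begin{equation}\label{mult}
\Big|\int\mu B\,\partial B'\Big|\lesssim[B][B'],\qquad \|B\|_4^2+\sup_y\int\frac{|B(x)|^2}{|x-y|}\,dx\lesssim[B]^2 .
\end{equation}

Consider a Hermitian line bundle over $I\times\R^2$ with a unitary connection, $[D_\alpha,D_\beta]=iF_{\alpha\beta}$. We write $\bar ff'$ for the Hermitian product and $D^2=D_1^2+D_2^2$. If $D_tf=iD^2f+\cS$, then $\rho=|f|^2$ and $j_k=\Im(\bar fD_kf)$ satisfy
\begin{equation}\label{laws}
\begin{gathered}
\partial_t\rho+2\nabla\cdot j=s:=2\Re(\bar f\cS),\\
\partial_tj_k+\partial_l\big(2\Re(\ol{D_kf}D_lf)-\tfrac12\partial_k\partial_l\rho\big)=\cF_k:=F_{tk}\rho+2F_{lk}j_l+\Im(\bar\cS D_kf+\bar fD_k\cS).
\end{gathered}
\end{equation}
We call $s$ the mass source and $\cF$ the force. Hence
\begin{equation}\label{one}
\frac d{dt}\int\nabla h\cdot j=\int2\nabla^2h(Df,Df)-\tfrac12\Delta^2h\,\rho+\nabla h\cdot\cF .
\end{equation}
For two such sections let $X=(x,y)\in\R^4$, $\Psi=f(x)\otimes f'(y)$, and
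\[
M_W[f,f']=\iint\nabla W\cdot\Im(\bar\Psi D\Psi)=\iint\nabla_xW\cdot j(x)\rho'(y)+\rho(x)\nabla_yW\cdot j'(y).
\]
By \eqref{laws}, with unprimed quantities evaluated at $x$ and primed ones at $y$,
\begin{equation}\label{two}
\frac d{dt}M_W=\cB_W+\iint\nabla_xW\cdot(\cF\rho'+js')+\nabla_yW\cdot(\rho\cF'+sj').
\end{equation}
Here $\cB_W=\iint\nabla^2W:\mathbb T$ and $\mathbb T_{AB}=2\Re(\ol{D_A\Psi}D_B\Psi)-\frac12\partial_A\partial_B|\Psi|^2$.

Let $\X=(1+|X|^2)^{1/2}$ and $\h(Z)=\nabla^2\X(Z,Z)=|Z|^2/\X-|X\cdot Z|^2/\X^3$. Inverting this form gives, for real $V$,
\begin{equation}\label{dual}
|V\cdot Z|^2\le\X\,(|V|^2+|V\cdot X|^2)\,\h(Z).
\end{equation}
Call $W$ \emph{conic} if it is the restriction to $X_0=1$ of a function of $(X_0,X)$ which is homogeneous of degree one and smooth away from the origin. The Hessian of that function annihilates $(1,X)$. So
\begin{equation}\label{conic}
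|\nabla^kW|\lesssim\X^{1-k},\qquad|\nabla^2W(Z,Z')|\lesssim\h(Z)^{1/2}\h(Z')^{1/2}.
\end{equation}
Let $0\le\chi\le1$ be a smooth function of $|x-y|/\X$, equal to $1$ on $[0,\frac1{20}]$ and to $0$ beyond $\frac1{10}$. Put
\[
S=\chi\,|x-y|,\qquad\mathcal C=\{|x-y|\le\X/10\}.
\]
On $\mathcal C$ we have $\la x\ra\sim\la y\ra\sim\X$. The weight $|x-y|-S$ is conic. For every weight used below, $|\nabla W|\lesssim1$ and $|\nabla^2W|\lesssim|x-y|^{-1}$. Thus $\nabla W$ is a bounded multiple of a test function in each variable.

\begin{lemma}\label{lbulk}
For some $c>0$,
\begin{align}
\cB_{\X}&\ge\iint2\h(D\Psi)+\tfrac32\X^{-3}|\Psi|^2,\label{b1}\\
\cB_S&\ge c[f\bar f']^2-C\iint\big(\h(D\Psi)+\X^{-3}|\Psi|^2\big),\label{b2}\\
\cB_S&\ge c[f\bar f']^2-C\iint_{\mathcal C}\Big(\h(D\Psi)+\frac{|\Psi|^2}{\X^2|x-y|}\Big).\label{b3}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from $-\Delta^2\X=3\X^{-3}+6\X^{-5}+15\X^{-7}$.

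Let $H$ be the Hessian of $|\cdot|$ on $\R^2$, evaluated at $x-y$. Let $Z_k=D_kf(x)\ol{f'(y)}+f(x)\ol{D_kf'(y)}$. Expanding both sides gives
\begin{equation}\label{sq}
\nabla^2|x-y|:\mathbb T=2H(Z,Z)-\tfrac12H_{kl}(\partial_{x_k}+\partial_{y_k})(\partial_{x_l}+\partial_{y_l})|\Psi|^2 .
\end{equation}
The last term integrates to zero. Following \cite{PV}, write $H=\frac12\int_{S^1}\delta(\nu\cdot(x-y))\,\nu\otimes\nu\,d\nu$. On a line $L$ orthogonal to $\nu$, the function $\nu\cdot Z$ is the kernel of an operator of rank at most two, with trace $\int_L\partial_\nu(f\bar f')$. Hence $|\int_L\partial_\nu(f\bar f')|^2\le2\iint_{L\times L}|\nu\cdot Z|^2$. Integrating over all lines and using the Plancherel theorem for the Radon transform,
\begin{equation}\label{radon}
[f\bar f']^2\lesssim\iint H(Z,Z).
\end{equation}
Now \eqref{b2} follows by applying \eqref{conic} to $|x-y|-S$.

For \eqref{b3}, write $\nabla^2S=\chi\nabla^2|x-y|+\mathsf E$. The matrix $\mathsf E$ is smooth, is supported in $\mathcal C$, and satisfies the same bounds as the Hessian of a conic weight, for the same reason. By \eqref{sq} and integration by parts, $\cB_S$ equals $2\iint\chi H(Z,Z)$ up to the error in \eqref{b3}.

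Take a partition of unity $\sum\varphi_i^2=1$ adapted to boundedly overlapping discs with centers $x_i$ and radii $r_i=\la x_i\ra/100$. Applying \eqref{radon} to $\varphi_if,\varphi_if'$ and summing bounds $\sum[\varphi_i^2f\bar f']^2$ by $\iint\chi H(Z,Z)$ plus the same error. Finally, let $B_i=\varphi_i^2f\bar f'$. Each dyadic annulus meets boundedly many discs. If $r_i\ll r_k$, then
\[
|\la B_i,B_k\ra_{\dot H^{1/2}}|\lesssim r_k^{-3}\|B_i\|_1\|B_k\|_1\lesssim(r_i/r_k)^{3/2}[B_i][B_k].
\]
Therefore $[\sum B_i]^2\lesssim\sum[B_i]^2$.
\end{proof}

We will replace $W$ by $\lambda W((X-(x_0,x_0))/\lambda)$, with $\lambda,x_0$ depending on time. At a time when $\lambda=1$ and $x_0=0$, this adds to \eqref{two} the term $-\iint\nabla^2W(V,\Im\bar\Psi D\Psi)$, where $V=(\dot x_0,\dot x_0)+\dot\lambda X$. Since $\h(V)\lesssim(|\dot x_0|+|\dot\lambda|)^2/\X$ and $\nabla^2|x-y|\,V=0$, the added term is at most
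\begin{equation}\label{move}
C(|\dot x_0|+|\dot\lambda|)\Big(\iint\frac{|\Psi|^2}{\X}\Big)^{1/2}\cY^{1/2}.
\end{equation}
Here $\cY=\iint\nabla^2W(D\Psi,D\Psi)$ if $W$ is conic and convex, $\cY=\iint_{\mathcal C}\h(D\Psi)$ if $W=S$, and $\cY=\iint\h(D\Psi)$ for any conic $W$. The analogous bound holds for \eqref{one}.

\section{Maps near a harmonic map}\label{shm}

We regard $u^*T\mathbb S^2$ as a complex line bundle, with $if=u\times f$ and $D=\Pi_u\partial$, where $\Pi_u$ is the tangential projection. Let
\[
D_\pm=D_1\pm iD_2,\qquad\partial_\pm=\partial_1\pm i\partial_2,\qquad a=\partial_1u-i\partial_2u,\qquad b=\partial_1u+i\partial_2u .
\]
Then $|a|^2+|b|^2=2|\nabla u|^2$ and $|a|^2-|b|^2=4\omega$. In degree one, $\|b\|_2=\epsilon$. Ground states have $b=0$.

All inequalities at a fixed time in Sections \ref{shm}--\ref{smor} are stated after using the symmetries to make $Q=Q_*$ at that time. The quantities in them are defined for general $Q$ by the same symmetries. We put
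\[
r=\la x\ra,\qquad\phi=u-Q,\qquad g=|\nabla\phi|+r^{-2}|\phi|,\qquad\omega_*=\tfrac12|\nabla Q_*|^2=4r^{-4}.
\]
Since $b=\partial_1\phi+u\times\partial_2\phi+\phi\times\partial_2Q$, we have $|b|\lesssim g$. Also $|\omega-\omega_*|\lesssim r^{-2}g+g^2$.

\begin{lemma}\label{lmod}
If $\epsilon$ is small, there is a $C^1$ family of ground states $Q(t)$ such that $\|g\|_2\lesssim\epsilon$ and
\begin{equation}\label{orth}
\int\phi\cdot\eta\,|\nabla Q|^2=0
\end{equation}
for every $\eta$ tangent at $Q$ to the family \eqref{gs}. Moreover $|\dot p|:=|\dot x_0|+|\dot\lambda|+|\dot{\mathcal R}|$ satisfies
\begin{equation}\label{pdot}
|\dot p|\lesssim\min(\epsilon,\|r^{-2}Db\|_2).
\end{equation}
\end{lemma}

\begin{proof}
By the rigidity theorem of \cite{BMS}, every finite energy map of degree one satisfies $\|\nabla(u-Q')\|_2\lesssim\epsilon$ for some ground state $Q'$. Normalize $Q'=Q_*$. By the Poincar\'e inequality on the sphere, $u-Q_*=c+O(\epsilon)$ in $L^2(\omega_*dx)$ for a constant vector $c$. Since $|u|=1$, we get $2c\cdot Q_*+|c|^2=O(\epsilon)$ in this space. As $c\cdot Q_*$ is orthogonal to constants, $|c|\lesssim\epsilon$.

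The implicit function theorem in $L^2(\omega_*dx)$ now gives $Q$ satisfying \eqref{orth}, with parameters within $O(\epsilon)$ of those of $Q_*$. Ground states close to $Q_*$ in $\dot H^1$ have close parameters. So $Q$ is the only solution of \eqref{orth} with $\|\nabla\phi\|_2\lesssim\epsilon$, and it is $C^1$ in time.

Differentiating \eqref{orth} bounds $|\dot p|$ by the integrals $\int u_t\cdot\eta\,\omega_*$. For \eqref{pdot}, use that $u_t=iD_-b$ and that $u_t=\partial_k(u\times\partial_ku-Q\times\partial_kQ)$.
\end{proof}

The difference $\phi$ need not be small in $L^\infty$. The next lemma uses only that it is small in BMO.

\begin{lemma}\label{lell}
Let $\epsilon$ be small, $R\ge1$ and $y\in\R^2$. For $p\in\{2,4,8\}$ and each of the weights $w=1$, $w=|x-y|^{-1}$, $w=(R+|x|)^{-7/4}$,
\begin{equation}\label{e0}
\|\nabla\phi\|_{L^p(w)}\lesssim\|b\|_{L^p(w)}+\|r^{-2}\phi\|_{L^p(w)}.
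\end{equation}
Furthermore,
\begin{gather}
\|r^{-2}\phi\|_p\lesssim_p\|r^{-7/8}b\|_2\qquad(2\le p<\infty),\label{e1}\\
\int_{|x|\le R}g^2\lesssim\int\min(1,R/|x|)^{7/4}|b|^2 .\label{e2}
\end{gather}
\end{lemma}

\begin{proof}
We have $\Delta u+2\partial_1u\times\partial_2u=\partial_1b-\partial_2(u\times b)$. Subtracting the same identity for $Q$,
\[
\Delta\phi=\partial_1(b-2\phi\times\partial_2Q)-\partial_2(u\times b+2\partial_1Q\times\phi)-2\partial_1\phi\times\partial_2\phi .
\]
Let $T_{kl}=\partial_k\partial_l\Delta^{-1}$. For scalar $\phi',\phi''$,
\[
\partial_k\Delta^{-1}(\partial_1\phi'\partial_2\phi''-\partial_2\phi'\partial_1\phi'')=[T_{k1},\phi']\partial_2\phi''-[T_{k2},\phi']\partial_1\phi''.
\]
If $w\in A_p$, then $T_{kl}$ is bounded on $L^p(w)$, and $[T_{kl},\phi']$ has norm at most $C\|\phi'\|_{BMO}$, with $C$ depending only on $p$ and the $A_p$ constant \cite{CRW,ABKP}. Our weights are uniformly in $A_1$, and $\|\phi\|_{BMO}\lesssim\epsilon$. Also $\nabla\phi\in L^p(w)$ by smoothness. Absorbing the commutators gives \eqref{e0}.

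Let $\mathcal N=\|r^{-7/8}\nabla\phi\|_2+\|\phi\|_{L^2(|x|\le1)}$. The Poincar\'e inequality on dyadic discs gives
\begin{equation}\label{poin}
\|\phi\|_{L^p(|x|\le R)}\lesssim_pR^{2/p+7/8}\mathcal N .
\end{equation}
So \eqref{e1} follows once $\mathcal N\lesssim\|r^{-7/8}b\|_2$. If this fails, there are maps with $\epsilon_n\to0$ and $\|r^{-7/8}b_n\|_2/\mathcal N_n\to0$. By \eqref{poin}, a subsequence of $\phi_n/\mathcal N_n$ converges weakly in $H^1_{loc}$, and strongly in $L^p_{loc}$ and $L^2(r^{-4}dx)$, to some $\eta$. By \eqref{e0}, $\eta\ne0$.

Since $Q\cdot\phi_n=-\frac12|\phi_n|^2$ and $\mathcal N_n\to0$, the limit $\eta$ is a section of $Q^*T\mathbb S^2$. Passing to the limit in the formula for $b_n$ gives $D_+\eta=0$. The section $\partial_1Q$ is holomorphic and has length $2r^{-2}$. So $\eta$ is $\partial_1Q$ times an entire function of $x_1+ix_2$, and by \eqref{poin} this function is a polynomial of degree at most two. Such sections form a space of real dimension six, which is therefore the tangent space to the family \eqref{gs}. Then \eqref{orth} gives $\eta=0$, a contradiction.

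Finally, \eqref{e2} follows from \eqref{e0} with $w=(R+|x|)^{-7/4}$ and from \eqref{e1}.
\end{proof}

\section{The differentiated Schr\"odinger map equation}\label{seq}

Let $\tau=D_+a=D_-b$ be the tension field, so that $u_t=i\tau$. Let $\Phi=a\bar b$ be the Hopf differential. On the sphere $F_{\alpha\beta}=-u\cdot(\partial_\alpha u\times\partial_\beta u)$. Consequently
\begin{equation}\label{curv}
\begin{gathered}
F_{12}=-\omega,\qquad D_\pm D_\mp=D^2\mp\omega,\\
F_{t-}:=F_{t1}-iF_{t2}=\tfrac12\partial_+\Phi=\tfrac12(a\bar\tau+\tau\bar b),\qquad F_{t+}:=\ol{F_{t-}},
\end{gathered}
\end{equation}
and
\[
D_tb=iD_+\tau=i(D^2-\omega)b,\qquad D_ta=iD_-\tau=i(D^2+\omega)a .
\]
We identify $\cF$ with $\cF_1-i\cF_2$ and $j$ with $j_1-ij_2$. Then $ij=\bar fD_-f-\frac12\partial_-\rho=\frac12\partial_-\rho-f\ol{D_+f}$. If $D_tf=i(D^2\mp\omega)f$, then \eqref{laws} gives $s=0$ and
\begin{equation}\label{force}
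\cF=\tfrac12\rho\,\partial_+\Phi+2i\omega j\mp\rho\,\partial_-\omega .
\end{equation}
Since $\Phi\partial_-\bar\Phi=|a|^2\tau\bar b+|b|^2a\bar\tau$, this becomes
\begin{equation}\label{fab}
\cF_b=\tfrac12\Phi\partial_-\bar\Phi-\partial_-(\omega|b|^2),\qquad\cF_a=\tfrac12\Phi\partial_-\bar\Phi+\partial_-(\omega|a|^2).
\end{equation}

\subsection{Subtracting the soliton}
Let $A=2\partial_1Q$, which is the field $a$ of $Q$. Put
\[
q=\Pi_uA,\qquad v=a-q,\qquad\tilde\Phi=v\bar b,\qquad m=\|b\|_2^2-\|v\|_2^2,
\]
\[
\cS_0=-\Pi_u\partial_tA,\qquad\cF^0=2i\omega_*j_b-|b|^2\partial_-\omega_*,\qquad e=r^{-3}g+r^{-2}g^2 .
\]
Note that $|\cS_0|\lesssim|\dot p|r^{-2}$ and $|D\cS_0|\lesssim|\dot p|(r^{-3}+r^{-2}g)$.

\begin{lemma}\label{lsub}
We have $|v|\lesssim g$, $|D_+q|\lesssim g/r$, $|m|\lesssim\int g^2/r$, and
\begin{align}
\cF_b&=\tfrac12\tilde\Phi\partial_-\ol{\tilde\Phi}+\cF^0+O(r^{-2}g^2|Db|+r^{-1}g^4)+\partial\,O(r^{-2}g|b|^2+g^4),\label{fb}\\
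\cF_v&=\tfrac12\tilde\Phi\partial_-\ol{\tilde\Phi}+\Im(\bar\cS_0Dv+\bar vD\cS_0)+O\big(e|Dv|+r^{-1}(eg+g^4)\big)+\partial\,O(eg+g^4),\label{fv}\\
s_v&=2\Re(\bar v\cS_0)+O(eg).\label{sv}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from $v=2\Pi_u\partial_1\phi-b$. Next, $D_\alpha q=\Pi_u\partial_\alpha A-(A\cdot u)\partial_\alpha u$. The resulting formula for $D_+q$ vanishes when $u=Q$, so $|D_+q|\lesssim r^{-3}|\phi|+r^{-2}|b|$.

Since $\|a\|_2^2-\|b\|_2^2=\|A\|_2^2=16\pi$, we have $m=\int2(a-A)\cdot A+(A\cdot\phi)^2$. Here
\[
\tfrac12(a-A)\cdot A=\nabla\phi\cdot\nabla Q+\omega_*Q\cdot\phi-(\phi\times\partial_2\phi)\cdot\partial_1Q .
\]
Using $-\Delta Q=2\omega_*Q$ and $Q\cdot\phi=-\frac12|\phi|^2$, we get $|m|\lesssim\int r^{-4}|\phi|^2+r^{-2}|\phi||\nabla\phi|$. The identity $\nabla\cdot(r^{-3}x)=-r^{-3}+3r^{-5}$ gives the Hardy inequality $\int r^{-3}|\phi|^2\lesssim\int g^2/r$. The bound on $m$ follows.

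In computing $(D_t-iD^2)q$, the terms $-(A\cdot u)u_t$ and $i(A\cdot u)\tau$ cancel. Thus $D_tv=i(D^2+\omega)v+\cS_0+i\mathcal P$, where
\[
\mathcal P=\Pi_u\Delta A-2(\partial_kA\cdot u)\partial_ku-(A\cdot\partial_ku)\partial_ku+\omega\Pi_uA .
\]
This expression vanishes when $u=Q$, because $D_+A=0$ there. Since $|\Delta A|\lesssim r^{-5}$, it follows that $|\mathcal P|\lesssim e$. This gives \eqref{sv}. The contribution of $i\mathcal P$ to the force is $O(e|Dv|)+\partial\,O(eg)$.

Finally, $\tilde\Phi\partial_-\ol{\tilde\Phi}=|v|^2\tau\bar b+|b|^2v\ol{D_+v}$. Subtract half of this from \eqref{force}. For $f=b$ the difference is
\[
\tfrac12(|a|^2-|v|^2)\tau\bar b+\tfrac12|b|^2(q\bar\tau+v\ol{D_+q})-\partial_-(\omega|b|^2).
\]
As $|a|^2-|v|^2=4\omega_*+O(r^{-2}g)$ and $\cF^0=2\omega_*\tau\bar b-\partial_-(\omega_*|b|^2)$, we obtain \eqref{fb}. For $f=v$ the difference is $\frac12va\,\ol{(vD_+q-qD_+v)}+\partial_-(\omega|v|^2)$, which gives \eqref{fv}.
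\end{proof}

\subsection{Second derivatives}
From now on $f,f'$ denote any of the second derivatives $\tau$, $\sigma_+=D_+b$, $\sigma_-=D_-a$. In estimates, $|f|$ is the sum of their lengths. We use three classes of products, each closed under conjugation:
\[
\sB_1:\ \Phi,\ |b|^2;\qquad\sB_2:\ a\bar f,\ b\bar f;\qquad\sB_3:\ f\bar f'.
\]
It will matter that $|a|^2$ is not in $\sB_1$. Let
\[
\mathcal E=\int|D_+\tau|^2-\tfrac12|b|^2|\tau|^2-\tfrac12\Re(ab\bar\tau^2).
\]

\begin{lemma}\label{lnull}
With $\sum$ denoting a linear combination with constant coefficients,
\begin{align*}
s_f&=\sum\sB_2\,\partial\sB_1,\\
\cF_f&=\sum\sB_2\,\partial\sB_2+\sum\sB_3\,\partial\sB_1+\partial\,O(|\nabla u|^2|f|^2)+O(|\nabla u|^5|f|),\\
\dot{\mathcal E}&=\int\sum\sB_3\,\partial\sB_2+O(|\nabla u|^4|f|^2).
\end{align*}
\end{lemma}

\begin{proof}
Commuting derivatives gives
\begin{align*}
D_t\tau&=iD_-D_+\tau+iF_{t-}b,\\
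D_t\sigma_+&=iD_+D_-\sigma_++iF_{t+}b-2iD_+(\omega b),\\
D_t\sigma_-&=iD_-D_+\sigma_-+iF_{t-}a+2iD_-(\omega a).
\end{align*}

\emph{The mass source.} By \eqref{curv}, only $\Im(b\bar\sigma_+\partial_+|a|^2)$ and $\Im(a\bar\sigma_-\partial_-|a|^2)$ need attention. We have $\partial_+|a|^2=\tau\bar a+a\bar\sigma_-$. So it suffices to show that
\[
(b\bar\sigma_+)(\tau\bar a),\qquad(b\bar\sigma_+)(a\bar\sigma_-),\qquad(a\bar\sigma_-)(a\bar\tau)
\]
are real modulo terms $\sB_2\partial\sB_1$. Use
\[
a\bar\tau+\tau\bar b=\partial_+\Phi,\qquad\tau\bar b+b\bar\sigma_+=\partial_-|b|^2,\qquad\sigma_+\bar a+b\bar\sigma_-=\partial_+\bar\Phi .
\]
The first two identities allow us to replace $b\bar\sigma_+$ by $a\bar\tau$. This turns the first product into $|a|^2|\tau|^2$ and identifies the second with the third. The second also equals $(a\bar\sigma_+)(b\bar\sigma_-)$, which the last identity turns into $-|a|^2|\sigma_+|^2$.

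\emph{The force.} Write $\psi_+=b$ and $\psi_-=a$. The indices $\pm$ in a factor $\psi_k$, $D_j\psi_k$ or $D_lD_j\psi_k$ are its \emph{letters}, and their number is its \emph{order}. A letter $\pm$ has weight $\pm1$ in an unconjugated factor and weight $\mp1$ in a conjugated one.

In \eqref{laws}, the terms containing $\cS$ equal $2\Im(\bar\cS D_kf)+\partial_k\Im(\bar f\cS)$. The gradient has the stated size. The rest of $\cF_f$ is a combination of monomials with two unconjugated and two conjugated factors, total weight $-1$, and orders $(3,2,1,1)$ or $(2,2,2,1)$. We reduce each monomial to $\pm|\tau|^2\tau\bar b$ modulo the terms in the statement, using
\begin{equation}\label{leib}
\partial_j(\psi\bar\psi')=D_j\psi\,\bar\psi'+\psi\,\ol{D_{-j}\psi'} .
\end{equation}

A factor of order three can be paired with an oppositely conjugated factor of order one. Then \eqref{leib} produces a term $\sB_2\partial\sB_2$ and a monomial of orders $(2,2,2,1)$.

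Next, using \eqref{leib} twice and commuting two derivatives,
\begin{equation}\label{swap}
D_j\psi_k\,\ol{D_l\psi_n}=D_{-l}\psi_k\,\ol{D_{-j}\psi_n}+\sum\partial\sB_2+O(|\nabla u|^4).
\end{equation}
Since $D_j\psi_k=D_k\psi_j$, this exchanges any two letters of oppositely conjugated second order factors, preserving their weights. Hence the six letters of the second order factors can be rearranged at will. Both weights occur among them.

After such a rearrangement we may suppose that the factor of order one is paired with $Db$ or $\ol{Db}$. Applying \eqref{leib} to this pair costs a term $\sB_3\partial\sB_1$, and the new factor of order one is $b$ or $\bar b$. Doing this at most twice makes it $\bar b$. A last rearrangement gives $\pm|\tau|^2\tau\bar b$.

So $\cF_f$ has the stated form up to a term $c|\tau|^2\tau\bar b$. The reduction remains valid, with no sextic terms, if $u$ is replaced by a complex valued function and $D$ by $\partial$. Take the function $e^{ix_1}$. Then all Hermitian products are constant, and the expressions for $\omega$ and $F_{t\pm}$ vanish. Each term of $\cF_f$ contains one of these expressions or a derivative of one. Since $|\tau|^2\tau\bar b\ne0$, we conclude that $c=0$.

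\emph{The energy.} The equation for $\tau$ is $D_t\tau=-i\mathcal L\tau$, where $\mathcal L$ is real-linear and symmetric, with quadratic form $\mathcal E$. Only the coefficients of $\mathcal L$ therefore contribute to $\dot{\mathcal E}$:
\[
\dot{\mathcal E}=\Re\int2iF_{t+}\tau\ol{D_+\tau}-i|\tau|^2\bar bD_+\tau-\tfrac i2(bD_-\tau+aD_+\tau)\bar\tau^2 .
\]
These monomials have orders $(3,2,2,1)$ and weight zero. If the factors of orders three and one are conjugated alike, integrate by parts once to change this. Then \eqref{leib} and \eqref{swap} reduce the integrand to $c|\tau|^4$, modulo a divergence and the terms in the statement. For the function $e^{ix_1}$ the real part of the original integrand vanishes. So again $c=0$.
\end{proof}

\section{Bilinear estimate: proof of Theorem \ref{t2}}\label{smor}

Let $D_\theta=x_1D_2-x_2D_1$, and define
\[
\cD_0=\iint\h(D(b\otimes b))+\X^{-3}|b\otimes b|^2,\qquad\cD=\cD_0+[|b|^2]^2,\qquad\cX=[v\bar b]^2,
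\]
\[
\ell=\int\frac{|b|^2}r\le\epsilon^2,\qquad z_R=R^{-3/2}\int_{|x|\le R}g^2\qquad(R=1,2,4,\dots).
\]
We will prove that
\begin{equation}\label{main}
\int_I(\cD+\cX)\,dt\lesssim\epsilon^3\sup_I\|\nabla^2u\|_2 .
\end{equation}
Theorem \ref{t2} then follows from \eqref{c2} below.

On the circle $|x|=R$, the operator $-iD_\theta$ has eigenvalues $k-\alpha_u$, $k\in\mathbb Z$, where by Stokes' theorem
\begin{equation}\label{flux}
\alpha_u=\frac1{2\pi}\int_{|x|\le R}\omega=\alpha+O(\epsilon),\qquad\alpha=\frac{2R^2}{1+R^2}.
\end{equation}

\begin{lemma}\label{lcon}
For every $y$ we have $\int g^2\X^{-1}dx\lesssim\int|b|^2\X^{-1}dx$. In particular $|m|\lesssim\ell$. Moreover,
\begin{gather}
\iint\Big(\frac{|Db|^2+|D_\theta b|^2}{r^2}+\frac{|b|^2}{r^3}\Big)(x)\,\frac{g(y)^2}{\X}\lesssim\cD_0,\label{c1}\\
\sum_Rz_R^2+\|g\|_8^4+\sup_y\int\frac{g(x)^4}{|x-y|}\,dx+\iint\frac{g(x)^2g(y)^2}{\X^2|x-y|}\lesssim\cD,\label{c2}\\
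\ell|\dot p|^2+\ell\int\frac{|b|^2+|Db|^2+|D_\theta b|^2}{r^3}+\iint\frac{|Dv(x)|^2|b(y)|^2+g(x)^2|Db(y)|^2}{\X^3}\lesssim\cD .\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
The first claim follows by dividing \eqref{e2} by $R$ and summing over $R\gtrsim\la y\ra$. It reduces \eqref{c1} to the same bound with $|b(y)|$ in place of $g(y)$.

The derivative terms in \eqref{c1} are handled by \eqref{dual}, with $V$ a constant vector in the $x$ variables or $V=(x^\perp,0)$. For $\frac12\le R\le\frac35$, the flux \eqref{flux} is bounded away from $\mathbb Z$, so $\oint|b|^2\lesssim\oint|D_\theta b|^2$. The Poincar\'e inequality for $|b|$ then gives $\int_{|x|\le3}|b|^2\lesssim\int_{|x|\le3}|Db|^2$.

For $|x|\ge3$ take $V=\X^{-2}(|y|^2x,-|x|^2y)$. It satisfies $V\cdot X=0$, $|V|\le|x|$, and
\[
\nabla\cdot\frac V{r^3\X}=\frac{2|y|^2-2|x|^2-3r^{-2}|x|^2|y|^2}{r^3\X^3}.
\]
This is at most $-\frac12r^{-3}\X^{-1}$ for $|x|\ge3$, and it is $O(\X^{-1})$ elsewhere. Multiply by $|b\otimes b|^2$, integrate by parts, and use \eqref{dual}. This completes \eqref{c1}.

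Let $z_R'$ be $z_R$ with $|b|$ in place of $g$. Then $\sum(z'_R)^2\lesssim\cD_0$. By \eqref{e2}, $z_R\lesssim\sum_{R'\ge R}(R/R')^{1/4}z'_{R'}$. Hence
\[
\iint\X^{-3}g(x)^2g(y)^2\sim\sum z_R^2\lesssim\cD_0,\qquad\|r^{-7/8}b\|_2^4\lesssim\cD_0 .
\]
The second and third terms in \eqref{c2} are now controlled by \eqref{e0}, \eqref{e1} and \eqref{mult}. For the last term, use the bound just displayed outside $\mathcal C$. On $\mathcal C$, use $2g(x)^2g(y)^2\le g(x)^4+g(y)^4$, which gives the bound $\int g^4/r$.

The first two terms in \eqref{c3} are controlled by \eqref{pdot}, \eqref{c1} and the inequalities
\[
\X\le\la x\ra\la y\ra,\qquad\la x\ra^{-3}\la y\ra^{-1}\lesssim\la x\ra^{-3}\X^{-1}+\X^{-3}.
\]
The term with $Db(y)$ is bounded by \eqref{c1}. For the term with $Dv$, apply the identity $\|Dv'\|_2^2=\|D_+v'\|_2^2+\int\omega|v'|^2$ to $v'=\X^{-3/2}v$. Since $D_+v=\tau-D_+q$, this gives
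\[
\int\X^{-3}|Dv|^2\,dx\lesssim\int\X^{-3}(|Db|^2+g^2+g^4)\,dx .
\]
Now use \eqref{c1} and \eqref{c2}.
\end{proof}

\begin{lemma}\label{lfb}
If $|\nabla_xW|\lesssim\la x\ra/\X$, $|\nabla^2W|\lesssim|x-y|^{-1}$ and $0\le\rho\lesssim g^2$, then
\[
\Big|\iint\nabla_xW\cdot\cF^0(x)\rho(y)\Big|\lesssim\cD_0,\qquad\Big|\iint\nabla_xW\cdot(\cF_b-\cF^0)(x)\rho(y)\Big|\lesssim\epsilon(\cD+\cX).
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{c1}. In \eqref{fb}, the first term contributes $O(\epsilon^2\cX)$ by \eqref{mult}, and the terms with $g^4$ contribute $O(\epsilon^2\cD)$. By the Cauchy--Schwarz inequality and \eqref{c2}, the other two contribute at most
\[
C(\epsilon^2\cD)^{1/2}\Big(\iint\Big(\frac{|Db(x)|^2}{r^2\X}+\frac{|b(x)|^2}{r^4|x-y|}\Big)g(y)^2\Big)^{1/2}.
\]
The integral is $O(\cD)$. Indeed, \eqref{c2} applies to its second part on $\mathcal C$, and \eqref{c1} applies to everything else.
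\end{proof}

In the rest of this section all weights move with $\lambda(t)$ and $x_0(t)$.

\subsection{The pair $(b,b)$}
We first take $W=\X$. On the circle $|x|=R$,
\[
x\cdot\cF^0=2\omega_*\big(\alpha|b|^2+\Im(\bar bD_\theta b)\big).
\]
On the $k$th eigenspace of $-iD_\theta$, this form has the coefficient $2\omega_*(k+O(\epsilon))$. Now $R^2\omega_*=\alpha(2-\alpha)$. So for $k\le-1$,
\[
2R^2\omega_*|k|\le4|k|\alpha\le(|k|+\alpha)^2\le\tfrac32(k-\alpha_u)^2 .
\]
Therefore
\begin{equation}\label{circle}
\oint x\cdot\cF^0\ge-\frac32\oint\frac{|D_\theta b|^2}{|x|^2}-C\epsilon\oint\omega_*|b|^2 .
\end{equation}
The angular directions in $x$ and $y$ are orthogonal to each other and to $X$. Hence
\[
\X\,\h(D\Psi)\ge|x|^{-2}|D_\theta^x\Psi|^2+|y|^{-2}|D_\theta^y\Psi|^2 .
\]
Since $\nabla_x\X=x/\X$, it follows from \eqref{circle} and \eqref{c1} that the two terms of \eqref{two} containing $\cF^0$ are together at least $-\frac32\iint\h(D\Psi)-C\epsilon\cD_0$. The term \eqref{move} is $O((\epsilon^2\ell|\dot p|^2\cD_0)^{1/2})=O(\epsilon\cD)$, both for $\X$ and for $S$. By \eqref{b1}, \eqref{b2} and Lemma \ref{lfb},
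\begin{equation}\label{m1}
\begin{aligned}
\tfrac d{dt}M_{\X}[b,b]&\ge\tfrac12\cD_0-C\epsilon(\cD+\cX),\\
\tfrac d{dt}M_S[b,b]&\ge c[|b|^2]^2-C\cD_0-C\epsilon(\cD+\cX).
\end{aligned}
\end{equation}

\subsection{The pair $(v,b)$}
Let $G$ be smooth and convex, with $G(\zeta)=\frac65$ for $\zeta\le1.1$ and $G(\zeta)=\zeta$ for $\zeta\ge1.3$. With $\zeta=\X/|y|$, put
\[
Y=|y|G(\zeta),\qquad\gamma=G'(\zeta),\qquad h_0(y)=Y(0,y),\qquad\Omega=\{\zeta\ge1.1\}.
\]
The weights $Y$ and $h_0$ are conic. On $\Omega$ we have $\la x\ra\sim\X$. On $\mathcal C$ we have $\zeta\ge1.3$, so $Y=\X$ and $\gamma=1$ there. Since $Y$ is a convex function of $(\X,|y|)$ with nonnegative partial derivatives $G'$ and $G-\zeta G'$, we have $\nabla^2Y\ge\gamma\h$.

Let $W=Y+\kappa S$ with $\kappa$ small, and let $U=\nabla_yW-\nabla h_0$. Both $\nabla_xW$ and $U$ are supported in $\Omega$, and
\[
|\nabla_yW|\lesssim\la y\ra/\X,\qquad|U|\lesssim\gamma .
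\]
The last bound needs proof only for $\zeta\le1.3$. There $0\le G-\frac65\le G'$, so $\nabla_yY=\frac65y/|y|+O(\gamma)$. The same holds for $\nabla h_0$, because $G'$ is increasing. Define
\[
M_2=M_W[v,b]+m(t)\int\nabla h_0\cdot j_b .
\]
Since $\dot m=-\int s_v$, the mass source enters $\dot M_2$ only through $\iint s_v(x)\,U\cdot j_b(y)$. We claim that
\begin{equation}\label{m2}
\dot M_2\ge c\cX-C\cD .
\end{equation}

Let $\Psi=v\otimes b$ and $\cY=\iint\nabla^2Y(D\Psi,D\Psi)$. By \eqref{conic}, \eqref{b3} and \eqref{c2}, we can fix $\kappa$ so that $\cB_W\ge\cY+c\cX-C\cD$. It remains to bound every other term by $C(\cD+\epsilon\cX+\cD^{1/2}\cY^{1/2})$. For \eqref{move} this follows from \eqref{c3}. For the force on $b$ it follows from Lemma \ref{lfb}, with $x$ and $y$ exchanged.

\emph{The correction.} By \eqref{one}, \eqref{conic}, \eqref{move} and \eqref{fb},
\[
\Big|\frac d{dt}\int\nabla h_0\cdot j_b\Big|\lesssim\int\frac{|b|^2+|Db|^2+|D_\theta b|^2}{r^3}+\ell|\dot p|^2+\cD+\cX .
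\]
After multiplication by $|m|\lesssim\ell$ this is $O(\cD+\epsilon^2\cX)$, by \eqref{c3}.

\emph{The terms of \eqref{fv} and \eqref{sv} without $\cS_0$.} The first term of \eqref{fv} contributes $O(\epsilon^2\cX)$. The others contribute at most a multiple of
\[
\iint_\Omega e(x)|b(y)|\big(|Dv(x)||b(y)|+g(x)|Db(y)|\big)+\frac{(eg+g^4)(x)}{|x-y|}|b(y)|^2 .
\]
By \eqref{c2}, $\iint_\Omega\X^3e(x)^2|b(y)|^2\lesssim\cD$. So the first part is $O(\cD)$ by \eqref{c3}. The second part is $O(\cD)$ by \eqref{c2}, since $eg\lesssim r^{-2}g^2+g^4$.

\emph{The terms with $\cS_0$.} We first show that
\begin{equation}\label{J}
J:=|\dot p|\iint_\Omega\frac{g(x)}{\la x\ra^2}\Big(\frac1{|x-y|}+\frac1{\la y\ra}+g(x)\Big)|b(y)|^2\lesssim\cD .
\end{equation}
Apply the Cauchy--Schwarz inequality with respect to $|b(y)|^2dx\,dy$ on $\Omega$. The three kernels are the geometric means of the pairs
\[
\Big(\frac{\la x\ra^{-2}}{|x-y|},\ \frac{\la x\ra^{-2}g(x)^2}{|x-y|}\Big),\qquad\Big(\frac{\la x\ra^{-9/4}}{\la y\ra^{3/4}},\ \frac{\la x\ra^{-7/4}g(x)^2}{\la y\ra^{5/4}}\Big),\qquad\Big(\frac{g(x)^2}{\la x\ra},\ \frac{g(x)^2}{\la x\ra^3}\Big).
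\]
The first member of each pair has integral $O(\ell)$. The second has integral $O(\cD)$ by \eqref{c2}; for the middle pair the integral is $O(\sum_{R'\lesssim R}(R'/R)^{1/4}z_Rz_{R'})$. So $J\lesssim(\ell|\dot p|^2\cD)^{1/2}\lesssim\cD$.

In the force, write $\Im(\bar\cS_0Dv+\bar vD\cS_0)=2\Im(\bar vD\cS_0)+\nabla\Im(\bar\cS_0v)$. Its contribution is $O(J)$.

For the mass source let $\Sigma=\cS_0\otimes b$. Then
\[
\Im(\bar\Sigma D_y\Psi)=\Re(\bar\cS_0v)j_b+\tfrac12\Im(\bar\cS_0v)\nabla|b|^2 .
\]
After an integration by parts in $y$, the contribution is $2\Im\iint\bar\Sigma\,U\cdot D_y\Psi+O(J)$. Split
\[
U\cdot D_y=\tilde U\cdot D+\frac{U\cdot y}{\la x\ra^2}\,x\cdot D_x,\qquad\tilde U=\Big(-\frac{U\cdot y}{\la x\ra^2}\,x,\ U\Big).
\]
The second piece contributes $O(J)$ after an integration by parts in $x$. For the first piece, $|\tilde U|+|\tilde U\cdot X|\lesssim\gamma$. By \eqref{dual}, it contributes at most
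\[
C\Big(\iint_\Omega\X|\Sigma|^2\Big)^{1/2}\cY^{1/2}\lesssim(\ell|\dot p|^2\cY)^{1/2}\lesssim\cD^{1/2}\cY^{1/2}.
\]
This proves \eqref{m2}.

\subsection{Conclusion}
Let $\mathcal M=M_{\X}[b,b]+\kappa_1M_S[b,b]+\kappa_2M_2$. Choose $\kappa_1$, then $\kappa_2$, then $\epsilon_*$ small. By \eqref{m1} and \eqref{m2}, $\dot{\mathcal M}\gtrsim\cD+\cX$. On the other hand,
\[
|\mathcal M|\lesssim\epsilon^3(\|Db\|_2+\|Dv\|_2)\lesssim\epsilon^3(\|\nabla^2u\|_2+\lambda^{-1}).
\]
Finally $\lambda^{-1}\lesssim\|\nabla u\|_4^2\lesssim\|\nabla^2u\|_2$, since a disc of radius $\lambda$ carries energy bounded below. This proves \eqref{main} and Theorem \ref{t2}. \qed

\section{Regularity: proof of Theorem \ref{t3}}\label{sreg}

Define $N$ by $\epsilon N^2=\sup_{[0,T]}\|\nabla^3u\|_2$. It suffices to reach a contradiction from
\begin{equation}\label{hyp}
T\le N^{1+\beta},\qquad N^{-\beta}\le\lambda(t)\le N^\beta\quad(0\le t\le T),
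\end{equation}
when $\beta$ is a small absolute constant and $N$ is large in terms of $u_0$.

In this section we do not normalize $\lambda$, and $r=\la x-x_0(t)\ra$. We write $A\preceq B$, or $A=O'(B)$, if $|A|\le CN^{C\beta}B$ with $C$ absolute. Thus $|\dot x_0|\preceq1$, $|q|\preceq r^{-2}$ and $|Dq|\preceq r^{-3}+r^{-2}|\nabla u|$. All time integrals are over $[0,T]$.

Interpolating between $\|\nabla\phi\|_2\lesssim\epsilon$ and $\|\nabla^3\phi\|_2\lesssim\epsilon N^2$ gives
\begin{equation}\label{sizes}
\|\nabla^2u\|_2+\|Dv\|_2+\|\nabla u\|_\infty+\|g\|_\infty\lesssim\epsilon N,\qquad\|Df\|_2\lesssim\epsilon N^2 .
\end{equation}
By \eqref{main}, $\int(\cD+\cX)\,dt\lesssim\epsilon^4N$. So $\Theta=1+\|g\|_8^{4/3}$ satisfies $\int\Theta^3dt\preceq N$. By interpolation with $\|g\|_2\lesssim1$,
\begin{equation}\label{theta}
\|g\|_3^3+\|g\|_4^2+\sup_y\int\frac{g(x)^2}{|x-y|}\,dx\lesssim\Theta .
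\end{equation}
Summing over all second derivatives, and taking suprema over test functions, define the finite quantities
\[
\Lambda=\int N^{-3}\big([v\bar f]^2+[b\bar f]^2\big)+N^{-5}[f\bar f']^2\,dt,
\]
\[
\mathsf F=N^{-3}\int\sup_\mu\Big|\int\mu\cF_f\Big|\,dt,\qquad\mathsf G=N^{-2}\int\sup_\mu\Big|\int\mu s_f\Big|\,dt,\qquad\Xi=1+\Lambda+\mathsf F .
\]

\subsection{Local smoothing}
Let $h$ be either $\la x\ra$ or the radial function with $h'(0)=0$ and $h''=\la x\ra^{-1.1}$. Use \eqref{one} with the weight $h(x-x_0(t))$. Let $\cY$ denote the integral of $\nabla^2h$ against the gradient of the section. Then
\begin{equation}\label{ls}
\Big|\frac d{dt}\int\nabla h\cdot j-2\cY\Big|\le\cY+C\sup_\mu\Big|\int\mu\cF\Big|+O'\Big(\int\frac\rho r\Big).
\end{equation}
For the second weight, $\nabla^2h\gtrsim r^{-1.1}$. We also have
\begin{equation}\label{qb}
|\nabla(q\bar b)|\preceq r^{-2}(|f|+|\nabla u|+|\nabla u|^2),
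\end{equation}
and so $[q\bar b]^2\le\|q\bar b\|_2\|\nabla(q\bar b)\|_2\preceq\Theta+\|r^{-2}f\|_2$. By \eqref{fab}, the force term in \eqref{ls} for $a$ or $b$ is therefore $O'(\cD+\cX+\Theta+\|r^{-2}f\|_2)$. Integrating \eqref{ls}, first for $a,b$ and then for $f$, gives
\begin{equation}\label{ls1}
\iint r^{-1.1}|f|^2\,dx\,dt\preceq N,\qquad\iint r^{-1.1}|Df|^2\,dx\,dt\preceq N^3\Xi .
\end{equation}

We record four consequences. First, let $K=\int r^{-0.99}|f|(N|f|+|Df|)\,dx$. Then $K\lesssim N^3$. H\"older's inequality gives $\int K\,dt\preceq(TN^3)^{0.1}(N^2\Xi)^{0.9}$, and hence
\begin{equation}\label{K}
\int\Theta K\,dt\le\Big(\int\Theta^3dt\Big)^{1/3}\Big(\int K^{3/2}dt\Big)^{2/3}\preceq N^{2.8}\Xi .
\end{equation}
In the same way $\iint|f|^2/r\preceq N^{1.2}$. So \eqref{ls} with $h=\la x\ra$ gives, second,
\begin{equation}\label{TV}
\int\Big|\frac d{dt}\int\nabla r\cdot j_f\Big|\,dt\lesssim N^3(\epsilon^2+\mathsf F)+O'(N^{1.2}).
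\end{equation}
Third, $|\nabla(q\bar f)|\preceq r^{-2}(|Df|+N|f|)$, so $\int[q\bar f]^2dt\preceq N^2\Xi$. Therefore
\begin{equation}\label{B2}
\int[\sB_2]^2\,dt\lesssim N^3\Lambda+O'(N^2\Xi).
\end{equation}
Fourth, $\Upsilon=|\nabla u|+|f|/N$ satisfies $\int\|\Upsilon\|_8^4dt\preceq N\Xi$. Hence
\begin{equation}\label{gain}
\iint r^{-2}\Upsilon|f|^2\,dx\,dt\le N^{1/3}\int\|\Upsilon\|_8^{4/3}\|r^{-1.2}f\|_2^{5/3}\,dt\preceq N^{5/3}\Xi .
\end{equation}

\subsection{The force and the mass source}
We insert Lemma \ref{lnull} into $\mathsf F$ and $\mathsf G$, writing $\Phi=v\bar b+q\bar b$ in $\sB_1$.

By \eqref{qb}, \eqref{ls1} and \eqref{gain}, the terms $\sB_3\partial(q\bar b)$ have $L^1_{t,x}$ norm $O'(N^{8/3}\Xi)$. The terms $\sB_2\partial(q\bar b)$ are pointwise $O'(r^{-2}(1+\Upsilon)|f|^2+|\nabla u|^4+|\nabla u|^5)$. Since $\|\nabla u\|_4^4+\|\nabla u\|_5^5\preceq\Theta^3$, they have $L^1_{t,x}$ norm $O'(N^{5/3}\Xi)$. For the sextic term,
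\[
\iint|\nabla u|^5|f|\,dx\,dt\lesssim\int\|g\|_8^4\|g\|_\infty\|f\|_2\,dt+O'(N^2)\lesssim\epsilon^6N^3+O'(N^2).
\]
All remaining terms are estimated by \eqref{mult}, \eqref{B2}, the definition of $\Lambda$, and $\int[v\bar b]^2+[|b|^2]^2\,dt\lesssim\epsilon^4N$. Thus
\begin{equation}\label{FG}
\mathsf F+\mathsf G\lesssim\Lambda+\epsilon^4+O'(N^{-1/3}\Xi).
\end{equation}

\subsection{The bilinear norms}
Use \eqref{two} with $W=\X+\kappa S$, centered at $x_0(t)$ and with scale one. In this subsection $x,y$ are measured from $x_0(t)$. By \eqref{b1} and \eqref{b2}, for small $\kappa$ the term $\cB_W$ controls both $\iint\h(D\Psi)$ and the square of the $\dot H^{1/2}$ norm of the product. So the motion of the center costs only $O'(\iint|\Psi|^2/\X)$, by \eqref{move}.

For the pair $(f,f')$, the bounds \eqref{sizes} give
\[
\int[f\bar f']^2\,dt\lesssim N^5\big(\epsilon^4+\epsilon^2(\mathsf F+\mathsf G)\big)+O'(N^{3.2}).
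\]

For the other products use the functionals $M_W[b,f]$ and $M_W[v,f]+m\int\nabla r\cdot j_f$. Recall that $|m|\lesssim\epsilon^2$ and $\dot m=-\int s_v$. Consider first the boundary terms, the force and mass source of $f$, the motion of the center, and the term containing \eqref{TV}. Together they contribute
\[
O\big(N^3(\epsilon^4+\epsilon^2(\mathsf F+\mathsf G))\big)+O'(N^{1.2}).
\]
The terms with $\tilde\Phi\partial_-\ol{\tilde\Phi}$ or $g^4$ in \eqref{fb} and \eqref{fv} contribute $O(\epsilon^2N^2\int(\cD+\cX)\,dt)=O(\epsilon^6N^3)$.

Let $e'=r^{-2}(1+g^2)$. What remains of $\cF_b$ and $\cF_v$ has the form
\[
O'\big(e'(|f|+g+r^{-3})\big)+\partial\,O'(e'g),
\]
and $s_v=O'(e'g)$. Owing to the correction, $s_v$ is paired with $\nabla_yW-\nabla\la y\ra$. Now
\begin{gather*}
|\nabla_xW|+|\nabla_yW-\nabla\la y\ra|\lesssim\frac{\la x\ra}{\X}\le\Big(\frac{\la x\ra}{\la y\ra}\Big)^{0.99},\\
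|\nabla^2W|\lesssim\Big(\frac{\la x\ra}{\la y\ra}\Big)^{0.99}\Big(1+\frac{1_{|x-y|\le1}}{|x-y|}\Big).
\end{gather*}
By \eqref{sizes} and \eqref{theta},
\[
\int r^{0.99}e'g\preceq\Theta,\qquad\int r^{0.99}e'\Big(|f|+g+r^{-3}+\frac{g\,1_{|x-y|\le1}}{|x-y|}\Big)dx\preceq N\Theta .
\]
So these terms are $O'(\Theta K)$ at each time, and \eqref{K} applies. Altogether,
\begin{equation}\label{La}
\Lambda\lesssim\epsilon^4+\epsilon^2(\mathsf F+\mathsf G)+O'(N^{-1/5}\Xi).
\end{equation}
Fix $\beta$ so that each of the finitely many factors $N^{C\beta}$ in this section is at most $N^{1/10}$. For $\epsilon_*$ small and $N$ large, \eqref{FG} and \eqref{La} give $\Lambda+\mathsf F\lesssim\epsilon^4$.

\subsection{The energy}
We have $\int g^4|f|^2\le\|g\|_8^4\|f\|_4^2\lesssim\epsilon^2N^3\cD$. So Lemma \ref{lnull}, \eqref{mult}, \eqref{ls1} and \eqref{B2} give
\[
\sup_{[0,T]}\mathcal E\le\mathcal E(0)+C\epsilon^4N^4+O'(N^{7/2}).
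\]
On the other hand $\Delta u=\tau-|\nabla u|^2u$ and $\|D\tau\|_2^2=\|D_+\tau\|_2^2+\int\omega|\tau|^2$. With \eqref{sizes} this yields $\|\nabla^3u\|_2^2\le C\mathcal E+C\epsilon^4N^4$. Hence
\[
\epsilon^2N^4\le C|\mathcal E(0)|+C\epsilon^4N^4+CN^{18/5}.
\]
This is false when $\epsilon_*$ is small and $N$ is large in terms of $u_0$. So \eqref{hyp} fails for such $N$. Since $2/(1+\beta)\le2-\beta$, Theorem \ref{t3} follows. \qed

\section{Proof of Theorem \ref{t1}}\label{sfin}

Ground states have infinite mass, so $\epsilon>0$. By scaling we may assume that $\|u(t)-\mathbf k\|_2=1$. For a function $w$ put $w^\flat(x)=w(x_0+x)-w(x_0-x)$. Then $\|u^\flat\|_2\le2$ and $|Q^\flat(x)|=4\lambda|x|/(\lambda^2+|x|^2)$. Hence, for $R\ge\lambda$,
\begin{equation}\label{mass}
\lambda\big(1+\log(R/\lambda)\big)^{1/2}\lesssim1+\|\phi^\flat\|_{L^2(|x|\le R)} .
\end{equation}
For $R=\lambda$ the last norm is $O(\epsilon\lambda)$. So $\lambda(t)\lesssim1$ at all times.

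Let $\delta(t)=\|\nabla\phi(t)\|_8$, which is positive by \eqref{mass}. By Morrey's inequality the last norm in \eqref{mass} is $O(\delta R^{7/4})$. Taking $R=\delta^{-4/7}$, we find that
\begin{equation}\label{log}
\lambda(t)^2\log(1/\delta(t))\lesssim1\qquad\text{whenever $\delta(t)$ is small.}
\end{equation}

Suppose that $T_+<\infty$. Then $\|\nabla^3u\|_2$ is unbounded, so Theorem \ref{t3} gives $\liminf_{t\to T_+}\lambda(t)=0$. After rescaling, \eqref{pdot} says that $|\frac d{dt}\lambda^2|\lesssim\epsilon$. Therefore $\lambda(t)^2\lesssim\epsilon(T_+-t)$.

Suppose that $T_+=\infty$. We may assume that $\lambda(t)\ge1/\log t$ for all large $t$, since otherwise there is nothing to prove. For large $T$, Theorem \ref{t3} and interpolation with the energy give $\sup_{[0,T]}\|\nabla^2u\|_2\lesssim T^{1-\beta/2}$. By Theorem \ref{t2}, there is a time $t\in[T/2,T]$ with $\delta(t)^4\lesssim T^{-\beta/2}$. At this time \eqref{log} gives $\lambda(t)^2\log t\lesssim1$. Letting $T\to\infty$ completes the proof. \qed

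\begin{thebibliography}{JXYZ26}

\bibitem[ABKP93]{ABKP} J. \'Alvarez, R. Bagby, D. Kurtz, C. P\'erez, \emph{Weighted estimates for commutators of linear operators}, Studia Math. 104 (1993).

\bibitem[BIKT11]{BIKT} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011).

\bibitem[BIKT13]{BIKT2} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions}, Duke Math. J. 162 (2013).

\bibitem[BMS21]{BMS} A. Bernand-Mantel, C. Muratov, T. Simon, \emph{A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree $\pm1$ harmonic maps from $\R^2$ to $\mathbb S^2$}, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem[BPT24]{BPT} I. Bejenaru, M. Pillai, D. Tataru, \emph{Near soliton evolution for 2-equivariant Schr\"odinger maps in two space dimensions}, preprint (2024).

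\bibitem[BT14]{BT} I. Bejenaru, D. Tataru, \emph{Near soliton evolution for equivariant Schr\"odinger maps in two spatial dimensions}, Mem. Amer. Math. Soc. 228 (2014).

\bibitem[CGT09]{CGT} J. Colliander, M. Grillakis, N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 62 (2009).

\bibitem[CH26]{CH} P.-H. Chung, D. Han, \emph{Nonscattering relative solitary waves below $4\pi$ for two-dimensional Schr\"odinger maps}, arXiv:2612.05966.

\bibitem[CRW76]{CRW} R. Coifman, R. Rochberg, G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976).

\bibitem[DM25]{DM} B. Dodson, J. Marzuola, \emph{Schr\"odinger maps to a K\"ahler manifold in two dimensions}, arXiv preprint (2025).

\bibitem[DS15]{DS} B. Dodson, P. Smith, \emph{A controlling norm for energy-critical Schr\"odinger maps}, Trans. Amer. Math. Soc. 367 (2015).

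\bibitem[GKT07]{GKT1} S. Gustafson, K. Kang, T.-P. Tsai, \emph{Schr\"odinger flow near harmonic maps}, Comm. Pure Appl. Math. 60 (2007).

\bibitem[GKT08]{GKT2} S. Gustafson, K. Kang, T.-P. Tsai, \emph{Asymptotic stability of harmonic maps under the Schr\"odinger flow}, Duke Math. J. 145 (2008).

\bibitem[GNT10]{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010).

\bibitem[Gra90]{Graf} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).

\bibitem[GS02]{GS} M. Grillakis, V. Stefanopoulos, \emph{Lagrangian formulation, energy estimates, and the Schr\"odinger map problem}, Comm. Partial Differential Equations 27 (2002).

\bibitem[IT24]{IT} M. Ifrim, D. Tataru, \emph{Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions}, arXiv:2404.09970.

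\bibitem[JXYZ26]{JXYZ} J. Jendrej, J. Xu, X. Yuan, L. Zhao, \emph{Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow}, arXiv:2610.20313.

\bibitem[Li23]{Li} Z. Li, \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces: energy critical case}, J. Eur. Math. Soc. 25 (2023).

\bibitem[McG07]{McG} H. McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations 32 (2007).

\bibitem[Mer01]{Merle} F. Merle, \emph{Existence of blow-up solutions in the energy space for the critical generalized KdV equation}, J. Amer. Math. Soc. 14 (2001).

\bibitem[MRR13]{MRR} F. Merle, P. Rapha\"el, I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).

\bibitem[Per14]{P} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014).

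\bibitem[PV09]{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[SSB86]{SSB} P.-L. Sulem, C. Sulem, C. Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. 107 (1986).

\bibitem[TZ26]{TZ} L. Tu, Y. Zhou, \emph{Low-regularity Schr\"odinger map flow on high-dimensional periodic domains}, arXiv:2606.12926.

\bibitem[Wei26]{Wei} X. Wei, \emph{Non-scattering Schr\"odinger maps below the harmonic-map energy}, arXiv:2612.00980.

\bibitem[WZZ23]{WZZ} J. Wei, Q. Zhang, Y. Zhou, \emph{Trichotomy dynamics of the 1-equivariant harmonic map flow}, arXiv:2301.09221.

\bibitem[Yaf93]{Yaf} D. Yafaev, \emph{Radiation conditions and scattering theory for $N$-particle Hamiltonians}, Comm. Math. Phys. 154 (1993).

\bibitem[Yin26]{Yin} Y. Yin, \emph{Construction of infinite time bubble tower solutions for energy critical equivariant Schr\"odinger maps}, arXiv:2610.05075.

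\end{thebibliography}
\end{document}
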